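# Asymptotic Formulas for Kronecker Coefficients and Uniform Bounds for Characters of the Groups $\mathcal S_n$ and $G(r,p,n)$

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We give an asymptotic formula for the Kronecker coefficient of any three partitions of $n$ whose diagrams have at most $n^{0.505}$ rows and columns. In particular, all of these coefficients are positive once $n$ is large. The formula rests on a bound for the irreducible characters of $\mathcal S_n$ that holds for every shape and every permutation. This bound proves a conjecture of Moore and Russell, and it extends to the complex reflection groups $G(r,p,n)$. Our method has features in common with that of Greene and Halverson and Ram, who compute characters from the diagonal matrix entries of a product of standard elements, one for each cycle. We find a module on which analogous elements commute and have norms controlled by the contents of boxes.

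## 1. INTRODUCTION

The Kronecker coefficient $g(\lambda,\mu,\nu)$ is the multiplicity of the irreducible character $\chi^\nu$ of the symmetric group $\mathcal S_n$ in the product $\chi^\lambda\chi^\mu$. No combinatorial rule for it is known, and deciding whether it is positive is NP-hard [IMW]. Write $f^\lambda=\chi^\lambda(1)$, and call a partition of $n$ *$A$-balanced* if its diagram has at most $A\sqrt n$ rows and at most $A\sqrt n$ columns. For balanced shapes one expects $g(\lambda,\mu,\nu)$ to be roughly $f^\lambda f^\mu f^\nu/n!$.

Pak, Panova and Yeliussizov [PPY] conjectured that any three shapes of nearly maximal dimension have a Kronecker coefficient of nearly maximal size. For three squares or three staircases the coefficient is positive [BB], and Pak and Panova [PP] conjectured that it is $\sqrt{n!}\,e^{-O(n)}$. Positivity is also known for two staircases and a typical third shape [LuS]. For three independent Plancherel-distributed shapes it follows from a second moment argument; see [Sel] for arguments of this kind. To our knowledge there has been no positivity theorem for arbitrary balanced triples.

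In this paper we show that, for all triples of $A$-balanced shapes with $1\le A\le n^{1/200}$ and $n$ large,
$$g(\lambda,\mu,\nu)=\frac{f^\lambda f^\mu f^\nu}{n!}\,\exp\bigl(L_1+L_2+o(1)\bigr),$$
where $L_1$ and $L_2$ are explicit in terms of the contents of the three diagrams (Theorem 4.2). This settles the two conjectures above. It also shows that the proportion of triples of partitions of $n$ with a nonzero Kronecker coefficient tends to $1$.

The main obstacle is to estimate characters. Let $|\pi|$ be the least number of transpositions with product $\pi$. For balanced $\lambda$ and fixed $\pi$, Biane [Bia] showed that $\chi^\lambda(\pi)/f^\lambda=O(n^{-|\pi|/2})$. Moore and Russell [MR] conjectured the bound $(C/\sqrt n)^{|\pi|}$ for all $\pi$, with $C$ depending only on $A$. After work of Roichman [Roi] and Rattan and Śniady [RS], Féray and Śniady [FS] proved that, for every $\lambda$,
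$$\frac{|\chi^\lambda(\pi)|}{f^\lambda}\le\Bigl[a\max\Bigl(\frac{\lambda_1}n,\frac{\lambda_1'}n,\frac{|\pi|}n\Bigr)\Bigr]^{|\pi|},$$
where $a$ is an absolute constant. Bounds suited to long permutations are given in [FL], [LaS], [TT]. For balanced shapes, [TT] gives $(C/\sqrt{|\pi|})^{|\pi|}$. When $|\pi|$ is near $n^{2/3}$, both [FS] and [TT] give only about $n^{-|\pi|/3}$, which is too weak for Kronecker coefficients. We prove that the term $|\pi|/n$ can be deleted (Corollary 2.10), as a consequence of a finer bound in terms of diagonal hooks (Theorem 2.9).

Greene [Gre] and Halverson and Ram [HR] compute a character by summing the diagonal entries of a standard element in Young's seminormal form. The entries split into one factor for each cycle, and the factors are determined by contents, which are the eigenvalues of the Jucys–Murphy elements. Taking absolute values in that sum loses too much cancellation. Our argument also involves a splitting into cycles and the use of contents, but in a different module. The character becomes a single diagonal entry of a product of commuting operators on an exterior algebra. Each operator is the sum of the diagonal entries of a matrix, and the seminormal form bounds the norm of that matrix. For $G(r,p,n)$ we use the bitrace method of [HR].

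Our matrices are an anticommuting version of the Gaussian matrices of [FS, §3], realized by the doubling device of Osterwalder and Schrader [OS]. The degree count in Section 4 is of the type used by Śniady [Sni]. The use of monotone words and of a truncated logarithm is borrowed from work on unitary integrals [GGN], [Nov].

**Remark.** Our results on Kronecker coefficients hold for $n$ beyond an absolute constant, which we have not computed. We have not tried to optimize the exponent $0.505$. It cannot be raised above $2/3$, because $g(\lambda,\mu,\nu)=0$ when $\nu'_1>\lambda'_1\mu'_1$. The character bounds hold for every $n$.

## 2. CHARACTERS OF THE SYMMETRIC GROUPS

For $\pi\in\mathcal S_s$, let $\operatorname{cyc}(\pi)$ be the number of cycles of $\pi$, so that $|\pi|=s-\operatorname{cyc}(\pi)$. Write $(n)_s=n(n-1)\cdots(n-s+1)$, and note that $(n)_s\ge(n/e)^s$ for $s\le n$.

**Shapes and Standard Tableaux.**

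The box $(x,y)$ of a partition $\lambda$ lies in row $x$ and column $y$, and its *content* is $\operatorname{ct}(x,y)=y-x$. The conjugate partition is $\lambda'$. The irreducible $\mathcal S_n$-module of shape $\lambda$ has a seminormal basis $\{v_L\}$ indexed by standard tableaux. If $L(i)$ is the box containing $i$, the Jucys–Murphy elements $X_i=\sum_{l<i}(l,i)$ act by
$$X_iv_L=\operatorname{ct}(L(i))\,v_L.\tag{2.1}$$
This is the symmetric group analogue of [HR, Prop. 2.7].

For each diagonal box $(i,i)\in\lambda$, let $h_i$ be its hook length, and let $\lambda[i]$ be the set of boxes $(x,y)\in\lambda$ with $x,y\ge i$. Then $\lambda[i]$ lies in a rectangle of size $\ell\times\ell'$ with $\ell+\ell'-1=h_i$. Since $\sum_ih_i=n$, we have
$$H_k(\lambda):=\sum_ih_i^k\le n\,h_1^{k-1}\qquad(k\ge1).\tag{2.2}$$

**Normalized Characters.**

Put $\hat\chi^\lambda=\chi^\lambda/f^\lambda$. For $\pi\in\mathcal S_s\subseteq\mathcal S_n$, define
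$$\Sigma^\lambda(\pi)=(n)_s\,\hat\chi^\lambda(\pi).\tag{2.3}$$
For $\rho,\rho'\in\mathcal S_s$, let $N^\lambda(\rho,\rho')$ be the number of maps $u\mapsto(x_u,y_u)$ from $\{1,\dots,s\}$ to the boxes of $\lambda$ such that $y$ is constant on the cycles of $\rho$ and $x$ is constant on the cycles of $\rho'$. The following formula was conjectured by Stanley and proved by Féray. We state it in the form given by Féray and Śniady, applied to $\pi^{-1}$.

**Theorem 2.4.** ([FS], Theorem 2) *For $\pi\in\mathcal S_s$ with $s\le n$,*
$$\Sigma^\lambda(\pi)=\sum_{\rho\in\mathcal S_s}\operatorname{sgn}(\rho)\,N^\lambda(\rho,\pi\rho^{-1}).$$

**Standard Elements.**

A *fermionic family* is a finite family $(a_b)$ of operators on a finite-dimensional Hilbert space such that
$$a_ba_{b'}+a_{b'}a_b=0,\qquad a_ba_{b'}^*+a_{b'}^*a_b=\delta_{bb'}.$$
The basic example is the exterior algebra on orthonormal vectors $e_b$, where $a_b^*$ is left multiplication by $e_b$.

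Take the exterior algebra with two generators for each box $b\in\lambda$. Let $a_b$ and $\tilde a_b$ be the corresponding operators, and let $\Omega$ be the unit element of the algebra. Define
$$\psi_b=a_b+\tilde a_b^{\,*},\qquad\phi_b=a_b^*-\tilde a_b.\tag{2.5}$$
The defining relations give three facts.

(1) Any two of the operators $\psi_b,\phi_{b'}$ anticommute, and each has square zero.
(2) Each of $(\psi_b/\sqrt2)$ and $(\phi_b/\sqrt2)$ is a fermionic family.
(3) $\langle\Omega,\psi_b\phi_b\Omega\rangle=1$.

Let $\Psi$ be the matrix with entry $\psi_{(x,y)}$ in position $(x,y)$, and let $\Phi$ be the matrix with entry $\phi_{(x,y)}$ in position $(y,x)$. Entries that do not correspond to a box of $\lambda$ are zero. The *standard element* of length $k$ is the sum of the diagonal entries of $(\Psi\Phi)^k$:
$$P_k=\sum_{x_1,y_1,\dots,x_k,y_k}\Psi_{x_1y_1}\Phi_{y_1x_2}\Psi_{x_2y_2}\cdots\Phi_{y_kx_1}.\tag{2.6}$$
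By (1), the operators $P_k$ commute.

**Proposition 2.7.** *Let $\pi\in\mathcal S_s$, with $s\le n$, have cycle lengths $k_1,\dots,k_m$, where fixed points count as cycles. Then*
$$\Sigma^\lambda(\pi)=\langle\Omega,P_{k_1}\cdots P_{k_m}\Omega\rangle.$$

*Proof.* For boxes $b_1,\dots,b_s$ and $b'_1,\dots,b'_s$ we claim that
$$\langle\Omega,\psi_{b_1}\phi_{b_1'}\cdots\psi_{b_s}\phi_{b_s'}\Omega\rangle=\det(\delta_{b_ub'_v}).$$
Both sides are alternating in the $b_u$ and in the $b'_v$, so we may assume that each list consists of distinct boxes. If some box occurs in only one list, the product changes the parity of the degree in the two generators of that box, and both sides vanish. Otherwise we may assume $b_u=b'_u$ for all $u$. Then the left side factors over the boxes and equals $1$, by (3).

By (2.6),
$$P_{k_1}\cdots P_{k_m}=\sum_{x,y}\ \prod_{u=1}^s\psi_{(x_u,y_u)}\,\phi_{(x_{\pi(u)},y_u)}.$$
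In the expansion of the determinant, $\rho\in\mathcal S_s$ contributes $\operatorname{sgn}(\rho)$ exactly when $(x_{\rho(u)},y_{\rho(u)})=(x_{\pi(u)},y_u)$ for all $u$. This says that $y$ is invariant under $\rho$ and $x$ is invariant under $\pi\rho^{-1}$. Now apply Theorem 2.4. $\square$

**Bounds.**

The next proposition depends on Theorem 5.1. That theorem concerns arbitrary fermionic families and uses nothing from this paper except (2.1), so we prove it separately in Section 5.

**Proposition 2.8.** *For $k\ge1$, the operator norm of $P_k$ satisfies $\|P_k\|\le 2k\,2^kH_k(\lambda)\le4^kH_k(\lambda)$.*

*Proof.* Sort the nonzero terms of (2.6) by the least value $i$ in the list $x_1,y_1,\dots,x_k,y_k$, and by the first place $t$ in the list where $i$ occurs. There are $2k$ possibilities for $t$. Consecutive indices form a box of $\lambda$, so $(i,i)\in\lambda$.

Fix $i$ and $t$. The indices before place $t$ range over the values $>i$, and those after it range over the values $\ge i$. Move the first $t-1$ factors of each term to the end. By (1), this multiplies every term by $(-1)^{t-1}$.

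The sum of these terms is therefore, up to sign, the $(i,i)$ entry of a product of $2k$ matrices. Each of them is obtained from $\Psi$ or $\Phi$ by replacing some entries with zero, and its remaining entries come from boxes of $\lambda[i]$. By (2) and Theorem 5.1, each has norm at most $\sqrt{2h_i}$. So the sum has norm at most $(2h_i)^k$. Summing over $i$ and $t$ gives the first inequality, and $2k\le 2^k$ gives the second. $\square$

Propositions 2.7 and 2.8 together give our bound.

**Theorem 2.9.** *Let $\lambda$ be a partition of $n$, and let $\pi\in\mathcal S_s$, with $s\le n$, have cycle lengths $k_1,\dots,k_m$. Then*
$$|\Sigma^\lambda(\pi)|\le4^s\prod_{l=1}^mH_{k_l}(\lambda),\qquad\text{and hence}\qquad|\hat\chi^\lambda(\pi)|\le(4e)^s\prod_{l=1}^m\ \sum_i\Bigl(\frac{h_i}n\Bigr)^{k_l}.$$

**Corollary 2.10.** *For every partition $\lambda$ of $n$ and every $\pi\in\mathcal S_n$,*
$$|\hat\chi^\lambda(\pi)|\le\Bigl(\frac{237\max(\lambda_1,\lambda_1')}{n}\Bigr)^{|\pi|}.$$
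*In particular, if $\lambda$ is $A$-balanced, then $|\hat\chi^\lambda(\pi)|\le(237A/\sqrt n)^{|\pi|}$.*

*Proof.* Apply Theorem 2.9 to the restriction of $\pi$ to the $s$ points that it moves. Then $s-m=|\pi|$ and $s\le2|\pi|$. By (2.2), the bound is at most $(16e^2h_1/n)^{|\pi|}$. Finally, $h_1<2\max(\lambda_1,\lambda'_1)$ and $32e^2<237$. $\square$

## 3. CHARACTERS OF THE GROUPS $G(r,p,n)$

In this section we extend Theorem 2.9 to the imprimitive complex reflection groups, with a constant independent of $r$ and $p$. These results are not needed in Section 4.

**Irreducible Representations.**

Let $r=pd$ and $\zeta=e^{2\pi i/r}$. The group $G(r,1,n)$ consists of the matrices $w=\operatorname{diag}(\zeta^{t_1},\dots,\zeta^{t_n})\,\pi$ with $\pi\in\mathcal S_n$. The subgroup $G(r,p,n)$ is defined by $\sum_ut_u\equiv0\pmod p$.

The irreducible $G(r,1,n)$-modules $V^\lambda$ are indexed by tuples $\lambda=(\lambda^{(j)})_{j\in\mathbb Z/r}$ of partitions whose sizes $n_j$ add up to $n$. Sort the standard tableaux of shape $\lambda$ by the function $\kappa:\{1,\dots,n\}\to\mathbb Z/r$ that records which component contains each number. This gives
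$$V^\lambda=\bigoplus_\kappa V_\kappa,\qquad V_\kappa=\bigotimes_jS^{\lambda^{(j)}}[\kappa^{-1}(j)],\tag{3.1}$$
where $S^\alpha[U]$ is the irreducible module of shape $\alpha$ for the symmetric group of the set $U$. Permutations act by relabeling, and $\operatorname{diag}(\zeta^{t_u})$ acts on $V_\kappa$ by the scalar $\zeta^{\sum t_u\kappa(u)}$.

We have $\dim V^\lambda=n!/\Pi(\lambda)$, where $\Pi(\lambda)$ is the product of the hook lengths of all the boxes. Put $H_k(\lambda)=\sum_jH_k(\lambda^{(j)})$.

**The Bitrace.**

Let $K_\lambda$ be the group of multiples $\delta\in\mathbb Z/r$ of $d$ such that $\lambda^{(j+\delta)}=\lambda^{(j)}$ for all $j$. Its order divides $n$. Each $\delta\in K_\lambda$ defines an operator $\tau_\delta$ on $V^\lambda$, which sends $V_\kappa$ to $V_{\kappa+\delta}$ by shifting the tensor factors. These operators commute with $G(r,p,n)$.

The irreducible $G(r,p,n)$-modules are the eigenspaces of $K_\lambda$ on the $V^\lambda$, and each has dimension $\dim V^\lambda/|K_\lambda|$; see [Ste] and [HR, §3]. If $\chi$ is the character of such an eigenspace, then orthogonality of the characters of $K_\lambda$, as in [HR, (3.14)], gives
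$$\frac{|\chi(w)|}{\chi(1)}\le\sum_{\delta\in K_\lambda}\frac{|\operatorname{tr}(w\tau_\delta)|}{\dim V^\lambda}.\tag{3.2}$$

**Theorem 3.3.** *Let $\chi$ be an irreducible character of $G(r,p,n)$ occurring in $V^\lambda$. Let $w\in G(r,p,n)$ have underlying permutation $\pi$. Let $k_1,\dots,k_m$ be the lengths of the nontrivial cycles of $\pi$, and let $s$ be their sum. Then*
$$\frac{|\chi(w)|}{\chi(1)}\le2\,(4e)^s\prod_{l=1}^m\frac{H_{k_l}(\lambda)}{n^{k_l}}.$$

We treat the two kinds of terms in (3.2) separately, keeping the notation of the theorem.

**Lemma 3.4.** *We have $|\operatorname{tr}(w)|/\dim V^\lambda\le4^s\prod_lH_{k_l}(\lambda)/(n)_s$.*

*Proof.* Only those $\kappa$ that are constant on the cycles of $\pi$ contribute to the trace. Fix the values of $\kappa$ on the nontrivial cycles. Let $\pi_j$ be the product of the nontrivial cycles with value $j$, and let $s_j$ be the number of points that it moves. We may assume $s_j\le n_j$.

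There are $(n-s)!/\prod_j(n_j-s_j)!$ ways to extend $\kappa$ to the fixed points. Each contributes a root of unity times $\prod_j\chi^{\lambda^{(j)}}(\pi_j)$. Since $\dim V^\lambda=n!\prod_jf^{\lambda^{(j)}}/n_j!$, we obtain
$$\frac{|\operatorname{tr}(w)|}{\dim V^\lambda}\le\frac1{(n)_s}\sum\ \prod_j|\Sigma^{\lambda^{(j)}}(\pi_j)|,$$
where the sum is over the assignments of values to the nontrivial cycles. Apply Theorem 2.9 to each factor and sum over the assignments. $\square$

**Lemma 3.5.** *Let $\delta\in K_\lambda$ have order $\gamma>1$. Then $\operatorname{tr}(w\tau_\delta)=0$ unless $\gamma$ divides the length of every cycle of $\pi$. In that case $s=n$ and*
$$|\operatorname{tr}(w\tau_\delta)|/\dim V^\lambda\le2^n\prod_lH_{k_l}(\lambda)/n!.$$

*Proof.* The summand $V_\kappa$ is stable under $w\tau_\delta$ only if $\kappa(\pi(u))=\kappa(u)+\delta$ for all $u$. This is the analogue of the laced tableaux of [HR], and it forces the divisibility. Such a $\kappa$ is determined by choosing, for each cycle, a coset of $\langle\delta\rangle$ and one of $\gamma$ starting values.

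For each coset, $w\tau_\delta$ permutes the $\gamma$ corresponding tensor factors of $V_\kappa$ cyclically. If $j$ represents the coset, the trace on these factors is, up to a root of unity, the value of $\chi^{\lambda^{(j)}}$ on the restriction of $\pi^\gamma$ to $\kappa^{-1}(j)$. This restriction has a cycle of length $k_l/\gamma$ for each cycle of length $k_l$ assigned to the coset.

For a permutation in $\mathcal S_{n_j}$ we have $\chi^{\lambda^{(j)}}=\Sigma^{\lambda^{(j)}}/\Pi(\lambda^{(j)})$. Apply Theorem 2.9 and sum over the choices of cosets and starting values. This gives
$$|\operatorname{tr}(w\tau_\delta)|\le\gamma^m\,4^{n/\gamma}\,\Pi(\lambda)^{-1/\gamma}\prod_l\frac{H_{k_l/\gamma}(\lambda)}\gamma.$$
So the ratio in the lemma is at most $2^n\,\Pi(\lambda)^{1-1/\gamma}\prod_lH_{k_l/\gamma}(\lambda)/n!$.

Let $\Gamma=(\prod h^h)^{1/n}$, where $h$ runs over all the diagonal hook lengths of $\lambda$. Every box on a diagonal hook of length $h$ has hook length at most $h$, so $\Pi(\lambda)\le\Gamma^n$. The function $t\mapsto\log\sum h^t$ is convex, and its derivative at $t=1$ is $\log\Gamma$. Hence $\Gamma^{k-k/\gamma}H_{k/\gamma}(\lambda)\le H_k(\lambda)$ whenever $\gamma$ divides $k$. Multiplying these inequalities over the cycles proves the lemma. $\square$

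*Proof of Theorem 3.3.* There are fewer than $n\le2^n$ nonzero elements $\delta\in K_\lambda$. By Lemma 3.5, their total contribution to (3.2) is at most the bound of Lemma 3.4. Now use $(n)_s\ge(n/e)^s$. $\square$

## 4. KRONECKER COEFFICIENTS

Throughout this section, $1\le A\le n^{1/200}$, and $\lambda^1,\lambda^2,\lambda^3$ are $A$-balanced partitions of $n$. We write $f_i=f^{\lambda^i}$, $\hat\chi_i=\hat\chi^{\lambda^i}$ and $g=g(\lambda^1,\lambda^2,\lambda^3)$. The letter $C$ denotes an absolute constant, which may change from line to line.

Define
$$Z(t)=\sum_{\pi\in\mathcal S_n}t^{|\pi|}\,\hat\chi_1(\pi)\hat\chi_2(\pi)\hat\chi_3(\pi),\qquad\log Z(t)=\sum_{j\ge1}L_jt^j,\tag{4.1}$$
where the logarithm is a formal power series with real coefficients. By orthogonality of characters, $g=f_1f_2f_3\,Z(1)/n!$. Writing $\hat\chi_i(2)$, $\hat\chi_i(3)$, $\hat\chi_i(2,2)$ for the values on a transposition, a $3$-cycle and a product of two disjoint transpositions, we have
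$$L_1=\binom n2\prod_i\hat\chi_i(2),\qquad L_2=2\binom n3\prod_i\hat\chi_i(3)+3\binom n4\prod_i\hat\chi_i(2,2)-\frac{L_1^2}2.$$

**Theorem 4.2.** *There is an absolute constant $n_0$ such that, for $n\ge n_0$,*
$$g(\lambda^1,\lambda^2,\lambda^3)=\frac{f_1f_2f_3}{n!}\,\exp\Bigl(L_1+L_2+O\bigl(A^{36}n^{-1/2}\bigr)\Bigr),$$
*with an absolute implied constant. In particular, $g(\lambda^1,\lambda^2,\lambda^3)>0$.*

The error term is $O(n^{-0.32})$. The number $L_1$ can be negative and of order $\sqrt n$, so $Z(1)$ can be exponentially smaller than its largest terms. For this reason we estimate $\log Z$ rather than $Z$. We need a bound on the growth of $Z$ and a bound on the early coefficients $L_j$. The first is where Section 2 is used.

**Lemma 4.3.** *For all complex $t$, we have $|Z(t)|\le\exp(CA^3\sqrt n\,|t|)$.*

*Proof.* Put $x=|t|\,(237A/\sqrt n)^3$. By Corollary 2.10,
$$|Z(t)|\le\sum_\pi x^{|\pi|}=\prod_{j<n}(1+jx)\le e^{xn^2/2}.\qquad\square$$

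**Configurations.**

Let $U$ be an ordered set with $s$ elements. A *monotone word* on $U$ is a finite, possibly empty, sequence of transpositions $(a_1,b_1),(a_2,b_2),\dots$ with $a_l<b_l$ and $b_1\le b_2\le\cdots$. Let $|W|$ denote the length of the word $W$. For $x>s-1$,
$$\sum_Wx^{-|W|}=\prod_{b=1}^s\Bigl(1-\frac{b-1}x\Bigr)^{-1}=\frac{x^s}{(x)_s}.\tag{4.4}$$

A *configuration* on $U$ is a tuple $\mathbf c=(\pi,\rho_1,\rho_2,\rho_3,W_1,W_2)$ in which

(1) $\pi$ is a permutation of $U$ without fixed points,
(2) $\rho_1,\rho_2,\rho_3$ are arbitrary permutations of $U$, and
(3) $W_1,W_2$ are monotone words on $U$.

Its *degree* is $|\pi|$, so a configuration of degree $j$ has $s\le2j$. Its *weight* is
$$\operatorname{wt}(\mathbf c)=n^{-2s-|W_1|-|W_2|}\prod_{i=1}^3\operatorname{sgn}(\rho_i)\,N^{\lambda^i}(\rho_i,\pi\rho_i^{-1}).$$
We call $\mathbf c$ *connected* if $U$ is nonempty and $\pi$, the $\rho_i$ and the transpositions in $W_1,W_2$ together generate a transitive group.

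**Lemma 4.5.** *For $1\le j\le n/2$,*
$$L_j=\sum_{s\le2j}\frac1{s!}\sum_{\mathbf c}\operatorname{wt}(\mathbf c),$$
*where the inner sum is over the connected configurations of degree $j$ on $\{1,\dots,s\}$.*

*Proof.* Sort the permutations in (4.1) by the set of points that they move. This gives
$$Z(t)=\sum_{s\le n}\frac1{s!}\sum_\pi t^{|\pi|}\,\frac{\Sigma^{\lambda^1}(\pi)\,\Sigma^{\lambda^2}(\pi)\,\Sigma^{\lambda^3}(\pi)}{(n)_s^{\,2}},$$
where $\pi$ runs over the elements of $\mathcal S_s$ without fixed points. Expand the numerator by Theorem 2.4, and expand each factor $1/(n)_s$ by (4.4). For $j\le n/2$, the coefficient of $t^j$ in $Z(t)$ is then the sum in the lemma taken over all configurations of degree $j$. These sums converge absolutely, since $s\le n$.

A configuration restricts to a connected configuration on each orbit of the group that it generates. Conversely, connected configurations on the blocks of a set partition combine in exactly one way. Indeed, monotone words on disjoint sets have exactly one monotone interleaving that preserves the order of each. Degrees add and weights multiply under this operation. The lemma now follows from the exponential formula. $\square$

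**Counting Connected Configurations.**

For a configuration $\mathbf c$ on $s$ points, define
$$E(\mathbf c)=\sum_{i=1}^3\bigl(\operatorname{cyc}(\rho_i)+\operatorname{cyc}(\pi\rho_i^{-1})\bigr)-4s-2|W_1|-2|W_2|.$$
Since $\lambda^i$ is $A$-balanced, $N^{\lambda^i}(\rho,\rho')\le(A\sqrt n)^{\operatorname{cyc}(\rho)+\operatorname{cyc}(\rho')}$. Therefore, if $\mathbf c$ has degree $j$,
$$|\operatorname{wt}(\mathbf c)|\le A^{6s}(\sqrt n)^{E(\mathbf c)}\le A^{12j}(\sqrt n)^{E(\mathbf c)}.\tag{4.6}$$

**Lemma 4.7.** *If $\mathbf c$ is connected of degree $j$, then $E(\mathbf c)\le2-j$.*

*Proof.* Let $m=\operatorname{cyc}(\pi)=s-j$, and let $o_i$ be the number of orbits of $\langle\pi,\rho_i\rangle$. The genus of a pair of permutations is nonnegative on each orbit, so
$$\operatorname{cyc}(\rho_i)+\operatorname{cyc}(\pi\rho_i^{-1})+m\le s+2o_i.$$
It follows that
$$E(\mathbf c)\le3m-s-2\Bigl(\sum_i(m-o_i)+|W_1|+|W_2|\Bigr).$$
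The permutation $\rho_i$ joins the $m$ cycles of $\pi$ into $o_i$ classes, and this can be done with $m-o_i$ identifications of pairs. Each transposition makes at most one identification. Since $\mathbf c$ is connected, the expression in parentheses is at least $m-1$. Hence $E(\mathbf c)\le m-s+2=2-j$. $\square$

**Lemma 4.8.** *Let $M$ be a positive integer, and let $\pi\in\mathcal S_s$ have cycle lengths $k_1,\dots,k_m$. Then*
$$\sum_{\rho\in\mathcal S_s}M^{\operatorname{cyc}(\rho)+\operatorname{cyc}(\pi\rho^{-1})}\le C^s\prod_{l=1}^m\bigl(M^{k_l+1}+s^{k_l}\bigr).$$

*Proof.* Let $G$ be an $M\times M$ matrix of independent standard complex Gaussian variables. By Wick's formula, the left side is $\mathbb E\prod_l\operatorname{tr}(GG^*)^{k_l}$; see [FS, §3].

We use two standard facts [Led], [Ver]. First, there is an absolute constant $C_0$ such that the set $\mathcal B$ of matrices of operator norm at most $C_0\sqrt M$ has probability at least $1/2$. Second, the Euclidean distance $\Delta$ from $G$ to any set of probability at least $1/2$ has a Gaussian tail, so that $\mathbb E\,\Delta^{2u}\le(Cu)^u$ for $u\ge1$.

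Write $G=G'+G''$, where $G'\in\mathcal B$ and the Hilbert–Schmidt norm of $G''$ is the distance $\Delta$ from $G$ to $\mathcal B$. The triangle inequality for the Schatten $2k$-norm gives
$$\operatorname{tr}(GG^*)^k\le4^k\bigl(C_0^{2k}M^{k+1}+\Delta^{2k}\bigr).$$
Multiply these inequalities, expand the product, and use $\mathbb E\,\Delta^{2u}\le(Cs)^u$ for $u\le s$. $\square$

**Proposition 4.9.** *If $n$ is large and $1\le j\le n^{0.57}$, then*
$$|L_j|\le(CA^{12})^j\Bigl(\frac{j^{3/4}}{\sqrt n}\Bigr)^{j-2}.$$

*Proof.* Put $M=\lceil2(2j)^{3/4}\rceil$. Then
$$j^{3/4}\le M\le5j^{3/4},\qquad M^2\ge4j,\qquad M^4\ge(2j)^3,$$
and $M\le\sqrt n$ when $n$ is large. For a connected configuration of degree $j$, Lemma 4.7 gives
$$(\sqrt n)^{E(\mathbf c)}\le(M/\sqrt n)^{j-2}\,M^{E(\mathbf c)}.$$
By Lemma 4.5 and (4.6), it is enough to show that, for each $s\le2j$,
$$\frac1{s!}\sum_{\mathbf c}M^{E(\mathbf c)}\le C^j,$$
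where the sum is now over all configurations on $\{1,\dots,s\}$.

Since $s\le M^2/2$, formula (4.4) with $x=M^2$ shows that the sum over each of $W_1$ and $W_2$ contributes a factor of at most $2^s$. By Lemma 4.8, the sums over $\rho_1,\rho_2,\rho_3$ and the factor $M^{-4s}$ together contribute at most $C^s$, times one factor for each cycle of $\pi$. For a cycle of length $k\ge2$, that factor is
$$M^{-4k}\bigl(M^{k+1}+s^k\bigr)^3\le4\bigl(M^{3-k}+(s^3/M^4)^k\bigr)\le8M.$$
Finally,
$$\frac1{s!}\sum_{\pi\in\mathcal S_s}(8M)^{\operatorname{cyc}(\pi)}=\binom{8M+s-1}s\le2^{8M+s}\le C^j.\qquad\square$$

**Proof of Theorem 4.2.**

*Proof.* Let $J=\lfloor n^{0.57}\rfloor$ and $L(t)=\sum_{j\le J}L_jt^j$. Recall that $A^{12}\le n^{0.06}$. For $j\le J$,
$$A^{12}j^{3/4}/\sqrt n\le n^{0.06+0.4275-0.5}=n^{-0.0125}.$$
So, for large $n$, Proposition 4.9 gives
$$|L_1|\le CA^{12}\sqrt n,\qquad|L_2|\le CA^{24},\qquad\sum_{j=3}^Je^j|L_j|\le CA^{36}n^{-1/2}.\tag{4.10}$$

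Consider the entire function $F(t)=Z(t)e^{-L(t)}-1$. By Lemma 4.3 and (4.10), $|F(t)|\le\exp(Cn^{0.56})$ on the circle $|t|=e$. By the definition of $L(t)$, the function $F$ vanishes to order at least $J+1$ at $t=0$. The maximum principle, applied to $F(t)/t^{J+1}$, gives
$$|F(1)|\le\exp(Cn^{0.56}-J-1)\le\exp(-n^{0.56})$$
for large $n$. Thus $Z(1)=e^{L(1)}(1+F(1))$ is positive. By (4.10), its logarithm is $L_1+L_2+O(A^{36}n^{-1/2})$. $\square$

**Special Cases.**

Let $u_i=n^{-3/2}\,\Sigma^{\lambda^i}(2)$ and $v_i=n^{-2}\,\Sigma^{\lambda^i}(3)$. Evaluating $\sum_lX_l$ and $\sum_lX_l^2$ by (2.1) gives
$$u_i=\frac2{n^{3/2}}\sum_{b\in\lambda^i}\operatorname{ct}(b),\qquad v_i=\frac3{n^2}\Bigl(\sum_{b\in\lambda^i}\operatorname{ct}(b)^2-\binom n2\Bigr).$$
These numbers are bounded when $A$ is fixed. Squaring the class sum of transpositions gives
$$\Sigma^\lambda(2,2)=\Sigma^\lambda(2)^2-4\Sigma^\lambda(3)-2n(n-1).$$
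Substituting these into the formulas for $L_1$ and $L_2$, we obtain the following.

**Corollary 4.11.** *Fix $A$. For $A$-balanced partitions of $n$, as $n\to\infty$,*
$$\log\frac{n!\,g}{f_1f_2f_3}=\frac{\sqrt n}2u_1u_2u_3+\frac{v_1v_2v_3}3+(u_1u_2u_3)^2-\frac14\sum_{i=1}^3(2v_i+1)\prod_{l\ne i}u_l^2+O(n^{-1/2}).$$

**Corollary 4.12.** *The following hold as $n\to\infty$.*

*(a) If $\lambda$ is a square, then $g(\lambda,\lambda,\lambda)\sim e^{-1/3}(f^\lambda)^3/n!$. If $\lambda$ is a staircase, then $g(\lambda,\lambda,\lambda)\sim e^{-1/24}(f^\lambda)^3/n!$.*

*(b) For fixed $A$, every triple of $A$-balanced partitions has $g=\sqrt{n!}\,e^{-O(n)}$.*

*(c) For fixed $c$, every triple with $f_1,f_2,f_3\ge\sqrt{n!}\,e^{-c\sqrt n}$ has $g=\sqrt{n!}\,e^{-O(\sqrt n)}$.*

*(d) The proportion of triples of partitions of $n$ with $g>0$ tends to $1$.*

*Proof.* (a) In both cases $u_i=0$. The sum of the squared contents is asymptotic to $n^2/6$ for the square and to $n^2/3$ for the staircase. So $v_i$ tends to $-1$ and to $-1/2$, respectively. Apply Corollary 4.11.

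(b) Every hook has length at most $2A\sqrt n$, so the hook formula gives $f_i\ge\sqrt{n!}\,e^{-O(n)}$. Also $f_i\le\sqrt{n!}$. Apply Corollary 4.11.

(c) Let $k$ be $\lambda_1$ or $\lambda_1'$. By the Robinson–Schensted correspondence, $(f^\lambda)^2/n!$ is at most the probability that a random permutation has an increasing subsequence of length $k$. This is at most $\binom nk/k!\le(e^2n/k^2)^k$. So the three shapes are $A$-balanced for some $A$ depending only on $c$, and Corollary 4.11 applies.

(d) By the theorem of Erdős and Lehner [EL], all but a vanishing proportion of the partitions of $n$ have $O(\sqrt n\log n)$ rows and columns. Apply Theorem 4.2. $\square$

Parts (b) and (c) contain the conjectures of [PP] and [PPY] described in Section 1.

## 5. THE NORM THEOREM

In this section we prove the estimate used in Proposition 2.8. An $\ell\times\ell'$ matrix of scalars of modulus one can have norm $\sqrt{\ell\ell'}$. If the entries form a fermionic family, the norm is much smaller. The proof is the usual computation of the spectrum of a Perelomov–Popov matrix (see [Bia]), carried out in an exterior algebra.

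We use one standard fact. A fermionic family with $M$ members generates a $*$-algebra isomorphic to the algebra of $2^M\times2^M$ matrices, and any two families with the same index set are related by a $*$-isomorphism that matches their members. So the norm of a matrix with entries in this algebra does not depend on the choice of family.

**Theorem 5.1.** *Let $B$ be any set of positions in an $\ell\times\ell'$ rectangle, and let $(a_b)_{b\in B}$ be a fermionic family. Let $T$ be the $\ell\times\ell'$ matrix with entry $a_b$ in each position $b\in B$ and zero elsewhere. Then*
$$\|T\|^2\le\ell+\ell'-1.$$

*Proof.* We may assume that the family is part of a fermionic family indexed by the whole rectangle. Changing the signs of the members outside $B$ gives another fermionic family, and $T$ is the average of the two full matrices. So it is enough to treat the case where $B$ is the whole rectangle.

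Let $U=\mathbb C^\ell$ and $U'=\mathbb C^{\ell'}$, and take the basic fermionic family on the exterior algebra $\Lambda(U\otimes U')$. Let $e_{xx'}$ be the matrix units on $U$. The relations give
$$TT^*=\sum_{x,x'}e_{xx'}\otimes\sum_ya_{xy}a_{x'y}^*=\ell'-\sum_{x,x'}e_{xx'}\otimes E_{x'x},\qquad E_{x'x}=\sum_ya^*_{x'y}a_{xy}.$$
The operator $E_{x'x}$ is the derivation of the exterior algebra induced by $e_{x'x}$, and it preserves the degree.

Regard $\Lambda^m(U\otimes U')$ as a subspace of $U^{\otimes m}\otimes U'^{\otimes m}$. Then $E_{x'x}$ is the sum of the actions of $e_{x'x}$ on the $m$ copies of $U$. The operator $\sum_{x,x'}e_{xx'}\otimes e_{x'x}$ interchanges the two factors of $U\otimes U$. So, if we number the additional copy of $U$ as $m+1$, then on $U\otimes\Lambda^m(U\otimes U')$ we have
$$TT^*=\ell'-X_{m+1},$$
where the Jucys–Murphy element $X_{m+1}$ acts by permuting the factors of $U^{\otimes(m+1)}$.

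Every irreducible $\mathcal S_{m+1}$-module in $U^{\otimes(m+1)}$ has a shape with at most $\ell$ rows. By (2.1), $X_{m+1}$ is diagonal in the seminormal basis, and its eigenvalues are contents of boxes of these shapes. They are therefore at least $1-\ell$. Hence $TT^*\le\ell'+\ell-1$ in every degree. $\square$
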